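\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathcal C}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\title{Gaussian fluctuations for the signature and other concordance invariants of random polygons.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the signature of the knot formed by a Gaussian or equilateral random polygon with $n$ edges is asymptotically normal, with a variance linear in $n$. This holds, with a polynomial rate of convergence, for every nonzero concordance homomorphism bounded by a multiple of the slice genus. The invariants of Rasmussen and of Ozsv\'ath and Szab\'o are examples.
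\\ \\
{\em Abstract in French:}
Nous montrons que la signature du n\oe ud form\'e par un polygone al\'eatoire gaussien ou \'equilat\'eral \`a $n$ c\^ot\'es est asymptotiquement normale, de variance lin\'eaire en $n$. Ceci vaut, avec une vitesse polynomiale, pour tout homomorphisme de concordance non nul born\'e par un multiple du genre en dimension quatre.
\end{abstract}

{\em Keywords and phrases}: random polygon, random knot, signature, concordance, central limit theorem.

{\em AMS 2020 subject classification numbers}: 60F05, 60G50, 57K10, 82D60.

{\em Running head}: Concordance invariants of random polygons.

\section{Introduction}\label{sec-intro}

Let $\mu$ be either the standard Gaussian law on $\R^3$, or the uniform law on the sphere of radius $\sqrt3$. Under $P$, the steps $X_1,X_2,\dots$ are independent with law $\mu$, and $S_k=X_1+\dots+X_k$. For $k\ge4$, $S_k$ has a continuous density $p_k$. We write $P_n$ for the law of $(X_1,\dots,X_n)$ conditioned on $S_n=0$, and $E_n$ for its expectation. Thus $P_n$ is exchangeable, and for $k\ge4$ the law of the first $n-k$ steps has density
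\begin{equation}\label{bridge}
p_k(-S_{n-k})/p_n(0)
\end{equation}
with respect to $P$. Under $P_n$, the closed polygon with vertices $S_0,\dots,S_{n-1}$ is almost surely an oriented knot, which we call $K_n$. These are the {\it Gaussian} and the {\it equilateral random polygon}, the standard models of an ideal ring polymer.

Let $\C$ be the smooth concordance group of oriented knots. Its addition is the connected sum, and the inverse of $K$ is the mirror image with reversed orientation, written $-K$. The slice genus $g_4$ is a subadditive and symmetric function on $\C$. We call $\nu:\C\to\R$ {\it admissible} if it is a homomorphism and $|\nu|$ is bounded by a multiple of $g_4$. The signature $\sigma$ is admissible \cite{Mur}. So are the Levine--Tristram signatures at roots of unity of prime order \cite{Tri}, the invariant $\tau$ of Ozsv\'ath and Szab\'o \cite{OS}, Rasmussen's invariant $\mathsf s$ \cite{Ras}, and each $\Upsilon(t)$ of \cite{OSS}. Our problem is to find the size and the limit law of $\nu(K_n)$.

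The study of knots in ring polymers goes back to Frisch and Wasserman \cite{FW} and Delbr\"uck \cite{Del}; see \cite{EZ} for a survey. Diao, Pippenger and Sumners \cite{DPS} in the Gaussian case, and Diao \cite{Diao} in the equilateral case, proved that $K_n$ is knotted with probability tending to one. The lattice analogue is in \cite{SW,Pip}. These proofs find small knotted summands. This gives lower bounds on nonnegative additive invariants, but it does not control the rest of the knot, which a signed invariant requires. To our knowledge, neither the order of magnitude nor the limit law of $\sigma(K_n)$ was known.

Central limit theorems for the signature are available for knots built along a line from a bounded number of strings. On a fixed braid group, the signature of the closure is a quasimorphism \cite{GG}, and any admissible invariant yields one \cite{Bra,BK}. The theorem of Bj\"orklund and Hartnick \cite{BH} then applies, and Dunfield and Tiozzo \cite{DT} used it for random positive 3-braids. For 2-bridge knots, Cohen, Lowrance, Madras and Raanes \cite{CLMR} found the mean of $|\sigma|$. Cohen et al.\ \cite{Coh} recently proved asymptotic normality for that family, and asked what such results suggest for knots in general. A random polygon has no such structure: a plane through it typically meets of the order of $\sqrt n$ edges, and parts far apart in time are entangled at all scales.

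Our main result is the following. We denote by $\Phi$ the standard normal distribution function.

\begin{theorem}\label{theo-main}
There is $\gamma>0$ such that the following holds in both models. For every admissible $\nu\neq0$, there are constants $v(\nu)>0$ and $C$ such that, for $n$ large enough,
\begin{equation}\label{main-var}
E_n[\nu(K_n)]=0,\qquad \Big|\frac{E_n[\nu(K_n)^2]}{n}-v(\nu)\Big|\le Cn^{-\gamma},
\end{equation}
and
\begin{equation}\label{main-clt}
\sup_{x\in\R}\Big|P_n\Big(\nu(K_n)\le x\sqrt{v(\nu)\,n}\Big)-\Phi(x)\Big|\le Cn^{-\gamma}.
\end{equation}
\end{theorem}

Admissible invariants form a vector space. By \eqref{main-var}, $v$ is a positive definite quadratic form on it. The Cram\'er--Wold device therefore gives a joint limit.

\begin{corollary}\label{cor-joint}
If $\nu_1,\dots,\nu_d$ are admissible and linearly independent, then the vector $n^{-1/2}(\nu_1(K_n),\dots,\nu_d(K_n))$ converges in law to a centered nondegenerate Gaussian vector.
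\end{corollary}

\begin{remark}
The corollary applies to $(\sigma,\tau,\mathsf s)$. Indeed, $(-\sigma,2\tau,\mathsf s)$ equals $(2,2,2)$ on the positive trefoil and $(8,12,12)$ on the torus knot $T_{4,5}$, and Hedden and Ording \cite{HO} found a knot with $\mathsf s\neq2\tau$. Thus the identity $\mathsf s=2\tau$, which holds for all alternating knots, holds for $K_n$ with probability $O(n^{-\gamma})$.

Note also that a projection of an equilateral polygon has on average about $\frac3{16}n\log n$ crossings \cite{DDKMS}. No such logarithm appears in \eqref{main-var}.
\end{remark}

A classical way to a central limit theorem for a functional of a walk is to halve the time interval repeatedly, and to bound the interaction between the halves. See Jain and Pruitt \cite{JP} and Le Gall \cite{LG} for the range, and Asselah \cite{A} for the $q$-norm of the local times, where the decomposition holds only approximately. Two obstacles arise here. First, $\nu$ is not given as a sum of local terms. Secondly, the two halves of the walk come close at about $\sqrt n$ places, which is the very scale of the fluctuations. The next proposition removes the first obstacle, with an error small enough to let us deal with the second.

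A {\it strand} is an oriented polygonal path with at least three vertices. A family of strands is in {\it general position} if any four (or fewer) of its vertices are affinely independent. A {\it chord} is the oriented segment from the last vertex of a strand to the first vertex of a strand, possibly the same one. A {\it closure} of the family is an oriented link made of all its strands and of some chords. A single strand $A$ has one closure, $\bar A$. In Section~\ref{sec-links} we attach to each oriented link $L$ a class $[L]\in\C$, by joining its components with bands. The interaction of two strands is
\[
\Delta(A,B)=[\bar A\cup\bar B]-[\bar A]-[\bar B]\in\C.
\]

\begin{proposition}\label{prop-dec}
There is $\delta\in(0,\frac1{20}]$ with the following property. Let $m\le4$, and let $A_1,\dots,A_m$ be random strands, each with a prescribed number of vertices, at most $n$. Assume that the joint law of the steps of any three (or fewer) of them is at most $C_0$ times a product of copies of $\mu$. Then, for $n$ large, there is a random variable $R$, depending only on the steps, with
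\[
E[R^2]\le C(\log n)^C\,n^{1-2\delta},\qquad C=C(C_0),
\]
for which the following holds. Whenever the strands are translated so as to be in general position, with their first vertices at mutual distances at most $\sqrt n\log^2n$, every closure $L$ satisfies
\begin{equation}\label{dec}
g_4\Big([L]-\sum_i[\bar A_i]-\sum_{i<j}\Delta(A_i,A_j)\Big)\le R.
\end{equation}
\end{proposition}

Here is an outline of the argument. Three walks in $\R^3$ come together at very few places. So space can be tiled by few cubes, in such a way that each cube of side larger than one meets at most two strands. Cutting the link along the faces costs a bounded number of band moves per intersection point, and a single plane already carries $\sqrt n$ such points. However, all but a polynomially small fraction of them can be removed by an isotopy. The reason is that near a typical point, at some scale, the walk arrives and leaves on the same side of the plane. This gives \eqref{dec}.

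It follows from \eqref{dec} that $\Delta$ is nearly additive in each of its arguments. Thus $\nu(\Delta(A,B))$ is close to a sum of interactions between short parts of $A$ and of $B$. Each of those is odd under a mirror symmetry, and the resulting cancellations bring $\nu(\Delta(A,B))$ below $\sqrt n$ by a power of $n$. At that point the halving argument can be run.

We do not compute $v(\nu)$. Whether Theorem~\ref{theo-main} holds for self-avoiding polygons is an open question, which our use of independent steps leaves untouched.

Section~\ref{sec-general} contains the notation and the topological lemmas. Proposition~\ref{prop-dec} is proved in Section~\ref{sec-dec}, and the interaction of two strands is bounded in Section~\ref{sec-pair}. Section~\ref{sec-clt} treats the variance and concludes the proof of Theorem~\ref{theo-main}. Two estimates on the geometry of the walk are proved in Section~\ref{sec-app}.

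\section{General considerations}\label{sec-general}

\subsection{Notation and basic estimates}

The letters $c,C$ denote positive constants whose values may change. We set $w=\log n$, and write $a\lesssim b$ if $a\le w^Cb$ for $n$ large. An event holds {\it with overwhelming probability} (w.o.p.) if its complement has probability at most $Ce^{-cw^2}$. An intersection of polynomially many such events, with uniform constants, still holds w.o.p. Distances are Euclidean, and $|x|_1$ is the $\ell^1$-norm.

The characteristic function $\hat\mu(\xi)$ is $e^{-|\xi|^2/2}$ or $\sin(\sqrt3|\xi|)/(\sqrt3|\xi|)$. From this and the local limit theorem,
\begin{equation}\label{llt}
|\hat\mu(\xi)|\le e^{-c\min(|\xi|^2,1)},\qquad \sup_xp_k(x)\le Ck^{-3/2}\quad(k\ge4),
\end{equation}
and $p_k(0)\ge ck^{-3/2}$ for $k$ large. The steps are sub-Gaussian, so that
\begin{equation}\label{tail}
P\Big(\max_{j\le k}|S_j|\ge\lambda\sqrt k\Big)\le Ce^{-c\lambda^2}.
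\end{equation}
By \eqref{bridge} and exchangeability, for $n$ large and any event $G$ depending on a fixed set of at most $4n/5$ steps,
\begin{equation}\label{abs}
P_n(G)\le CP(G).
\end{equation}
Since $\mu$ charges no plane, the walk is $P$-almost surely in general position. By \eqref{abs}, so is $K_n$, because any four of its vertices lie on an arc with at most $3n/4$ steps.

A {\it walk strand} is a strand whose steps are independent with law $\mu$. We write $A*B$ for the strand which lists the vertices of $A$, and then those of $B$. The {\it flip} $A^*$ of a polygonal path $A$ has the same first vertex, and the same steps taken in the opposite order. It is the image of $A$ under the point reflection exchanging its endpoints, with the orientation reversed. A point reflection reverses the orientation of $\R^3$, so flipping $A$ turns the knot $\bar A$ into $-\bar A$. Flipping a sub-path preserves both $P$ and $P_n$, and leaves the rest of the path in place.

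\subsection{Links and the concordance group}\label{sec-links}

All links are oriented and piecewise linear, and all band moves respect orientations. We write $c(L)$ for the number of components, $-L$ for the reversed mirror image, and $\sqcup$ for split union. A band move can be undone by a band move. The one fact we need from four dimensions is that
\begin{equation}\label{cob}
g_4(K-K')\le b/2\quad\text{if the knots $K,K'$ are related by $b$ band moves.}
\end{equation}
Indeed, the moves trace out a connected cobordism of genus $b/2$.

For each isotopy class of nonempty links $L$, fix a knot obtained from $L$ by $c(L)-1$ band moves, and let $[L]$ be its class. For a split union of two knots, we choose their connected sum. We set $[\emptyset]=0$. A similar device is used for braid closures in \cite{Bra,BK}.

\begin{lemma}\label{lem-links}
\begin{enumerate}
\item[(a)] If $L,L'$ are related by $b$ band moves, then $g_4([L]-[L'])\le b+c(L)+c(L')$.
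\item[(b)] $g_4([\bigsqcup_jL_j]-\sum_j[L_j])\le\sum_jc(L_j)$.
\item[(c)] $g_4([L]+[-L])\le c(L)$.
\item[(d)] If $L$ is made of $e$ segments, then $g_4([L])\le e^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Point (a) follows from \eqref{cob}. In (b) and (c), we compare two knots obtained from the same link $M$, each by $c(M)-1$ band moves, and use \eqref{cob} again. For (d), take a diagram with $x\le e^2/2$ crossings. The oriented resolutions of its crossings are $x$ band moves, which produce an unlink with at most $c(L)+x$ components. Hence the knot chosen for $L$ is at most $2c(L)+2x$ band moves away from the unknot, and $c(L)+x\le e^2$.
\end{proof}

\subsection{Cutting a link along cubes}\label{sec-cut}

Band moves were used in \cite{BKLMR,CLMR} to cut a 2-bridge knot into summands. We need to cut in three directions at once.

Fix $\zeta\in\R^3$. A {\it dyadic cube} is a set $\zeta+s(k+[0,1]^3)$, with $k\in\Z^3$ and $s\in\{1,2,4,\dots\}$. Consider a tiling of $\R^3$ by dyadic cubes, which we call {\it cells}. A {\it wall} is a two-dimensional intersection of two cells. It is a face of the smaller one.

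Let $\Gamma$ be a finite union of oriented embedded polygonal arcs, called {\it pieces}, which meet only at common endpoints. Assume that $\Gamma$ is transverse to the walls and misses their boundaries, and that no endpoint lies on a wall. A {\it puncture} is a point of $\Gamma$ on a wall. Suppose that we are given disjoint pairs of punctures, the two members of a pair being on the same wall and crossing it in opposite directions. The remaining punctures are {\it free}. Let $N$ be the number of punctures, and $N_0$ the number of free ones.

\begin{lemma}\label{lem-cut}
To each cell $Q$ and each link $L\subset\Gamma$, oriented as its pieces and with at most four components, one can attach $\phi_Q(L)\in\C$ so that:
\begin{enumerate}
\item[(i)] $\phi_Q(L)$ depends only on $L\cap Q$, and vanishes if this set is empty;
\item[(ii)] $g_4\big([L]-\sum_Q\phi_Q(L)\big)\le C(1+N+N_0^2)$;
\item[(iii)] if $\Gamma\cap Q$ is made of $e$ segments and all punctures on $\partial Q$ are free, then $g_4(\phi_Q(L))\le Ce^2$,
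\end{enumerate}
provided the two members of each pair belong to the same piece.
\end{lemma}

\begin{proof}
Join the two members of each pair by a polygonal arc in the interior of their wall. We take these arcs disjoint from each other and from the other punctures. This is possible because finitely many disjoint arcs and points do not disconnect an open square.

\step1 We define $\phi_Q$. The tangle $T_Q=L\cap Q$ has $p_Q$ endpoints, half of them incoming. It contains both members of a pair or none. We build a model tangle $T_Q^0$ with the same oriented endpoints. First, we match incoming and outgoing free endpoints, and join them by disjoint arcs of two segments each, whose middle vertices are generic interior points of $Q$. Then, we join the members of each pair by their arc, pushed slightly into $Q$.

Next, choose $p_Q/2$ disjoint arcs on the sphere $\partial Q$, each joining an incoming to an outgoing endpoint. They close $T_Q$ and $T_Q^0$ into links $\widehat T_Q$ and $\widehat T_Q^0$. All choices are made as functions of $L\cap Q$, and we set
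\[
\phi_Q(L)=[\widehat T_Q]-[\widehat T_Q^0].
\]
This gives (i).

\step2 Let $T'$ be any tangle outside $Q$ which completes $T_Q$ to a link. Thicken the $p_Q/2$ arcs on $\partial Q$ in the normal direction. The corresponding band moves turn $T_Q\cup T'$ into a split union $\widehat T_Q\sqcup\widehat T'$. They also turn $T_Q^0\cup T'$ into $\widehat T_Q^0\sqcup\widehat T'$. Therefore
\begin{equation}\label{exchange}
(T_Q\cup T')\sqcup\widehat T_Q^0\quad\text{and}\quad(T_Q^0\cup T')\sqcup\widehat T_Q\quad\text{are related by $p_Q$ band moves.}
\end{equation}

Under the hypothesis of (iii), take $T'$ with four segments per arc: move radially away from $Q$ at each endpoint, and join the resulting points in pairs through generic middle vertices. Then $T_Q\cup T'$ and $T_Q^0\cup T'$ have at most $Ce$ segments. So (iii) follows from \eqref{exchange} and Lemma~\ref{lem-links}.

\step3 Let $L^0=\bigcup_QT_Q^0$. We apply \eqref{exchange} to the cells meeting $L$, one after the other. This shows that
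\[
L\sqcup\bigsqcup_Q\widehat T_Q^0\qquad\text{and}\qquad L^0\sqcup\bigsqcup_Q\widehat T_Q
\]
are related by $\sum_Qp_Q\le2N$ band moves. Both links have at most $C(1+N)$ components. By Lemma~\ref{lem-links}(a,b),
\[
g_4\Big([L]-[L^0]-\sum_Q\phi_Q(L)\Big)\le C(1+N).
\]
If the push-offs of Step 1 are small enough, the two copies of the arc of a pair bound a thin disc which misses the rest of $L^0$. So $L^0$ is the split union of an unlink and of a link with at most $2N_0$ segments. It has at most $N$ components. Lemma~\ref{lem-links}(b,d) gives $g_4([L^0])\le N+4N_0^2$, and (ii) follows.
\end{proof}

\section{The approximate decomposition}\label{sec-dec}

This section proves Proposition~\ref{prop-dec}. Randomness enters only through the two lemmas of Section~\ref{sec-geom}, which are proved in the Appendix.

\subsection{Two geometric estimates}\label{sec-geom}

Let $s\le\sqrt n$ be a power of two. Starting from its first vertex, we cut a strand into {\it $s$-blocks} of $s^2$ consecutive edges, the last block being possibly shorter. A $2s$-block is a union of at most four $s$-blocks, and at the largest scale a strand with at most $n$ vertices has at most four blocks. Set $\Lambda=w^{C_1}$. A family of strands is {\it regular} if the following holds for every such $s$.
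\begin{enumerate}
\item[(R1)] Each $s$-block has diameter at most $ws$.
\item[(R2)] For each strand and each line, at most $\Lambda$ of the $s$-blocks come within $ws$ of the line.
\item[(R3)] For any two of the strands, arbitrarily translated, at most $\Lambda\sqrt n/s$ of the $s$-blocks of one come within $ws$ of the other.
\item[(R4)] For any three of the strands, arbitrarily translated, the points within $ws$ of all three can be covered by $\Lambda$ balls of radius $s$.
\end{enumerate}

\begin{lemma}\label{lem-reg}
If $C_1$ is large enough, three independent walk strands with at most $n$ vertices each are regular w.o.p.
\end{lemma}

For $e\in\{1,2,3\}$, consider the thick cup, open in the direction of the $e$-th axis,
\[
U_e=\{x\in\R^3:\ 1\le|x|_1\le3,\ x_e\le1/2\}.
\]
Set $\rho=n^{1/4}$. A vertex $a$ of a strand $A$ is {\it exposed} if, for each $e$, there is $t\in[n^{1/8},\rho]$ such that $A$ misses $a+tU_e$.

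\begin{lemma}\label{lem-exp}
There is $\alpha>0$ such that any given vertex of a walk strand fails to be exposed with probability at most $Cn^{-\alpha}$.
\end{lemma}

We fix $\delta=\min(\alpha/4,1/20)$. Let $A_1,\dots,A_m$ be a regular family, placed as in Proposition~\ref{prop-dec}, and let $H$ be its number of non-exposed vertices. We shall prove the deterministic bound
\begin{equation}\label{det}
g_4\Big([L]-\sum_i[\bar A_i]-\sum_{i<j}\Delta(A_i,A_j)\Big)\lesssim n^{1/2-\delta}+n^{\delta-1/2}H.
\end{equation}

\subsection{A choice of cells}\label{sec-cells}

Let $\Gamma$ have as pieces the $m$ strands and all $m^2$ chords. By (R1), $\diam\Gamma\lesssim\sqrt n$. An edge of a strand is {\it bad} if its first vertex is not exposed, or if it comes within $12\rho$ of another piece. By (R2) and (R3) with $s\in[\rho,2\rho)$, there are $\lesssim H+n^{3/4}$ bad edges.

Let $r$ be the power of two in $(n^{1/2-\delta}/2,\,n^{1/2-\delta}]$. An {\it $r$-plane} is a plane containing a face of a dyadic cube of side $r$. If the origin $\zeta$ of the grid is uniform in $[0,r]^3$, an edge with step $X$ meets on average $|X|_1/r\le\sqrt3w/r$ of the $r$-planes. So we can fix $\zeta$ such that
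\begin{equation}\label{shift}
\text{the bad edges meet the $r$-planes in $\lesssim(H+n^{3/4})/r$ points.}
\end{equation}
We also take $\zeta$ generic: no vertex lies on a plane of the unit grid, and $\Gamma$ misses the lines of this grid.

Start from the tiling by cubes of side $r$. Subdivide a cube of side $s\ge2$ into eight whenever its closed $s$-neighborhood meets three strands, or meets a strand and a chord. The cubes left at the end are our cells. At each scale, the number of subdivided cubes is $\lesssim1$. This follows from (R4) for the first rule, and from (R1) and (R2) for the second. Consequently,
\begin{equation}\label{count}
\text{the number of cells and walls within $r$ of $\Gamma$ is $\lesssim n^{3\delta}$.}
\end{equation}

We need two bounds for a strand $A$ and a wall $W$ of side $s$. With $A\cdot W$ their algebraic intersection number,
\begin{equation}\label{wall}
\#(A\cap W)\lesssim s,\qquad|A\cdot W|\lesssim1.
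\end{equation}
The first is (R2) at scale 1, since $W$ lies within distance 1 of a union of $s+1$ lines. For the second, start from the blocks of the largest scale. Split an $s'$-block with $s'\ge2$ into its $s'/2$-blocks whenever it comes within $ws'$ of $\partial W$. By (R2), at most $4\Lambda$ blocks are split at each scale, so we end with $\lesssim1$ blocks. A final block is either a single edge or, by (R1), is contained in a ball which misses $\partial W$. The trace of such a ball on the plane of $W$ lies inside $W$ or outside $W$. In all cases, the block contributes $0$ or $\pm1$ to $A\cdot W$.

\subsection{Pushing the strands off the walls}\label{sec-push}

A puncture is {\it movable} if it lies on an $r$-plane and on an edge of a strand which is not bad, and if it is farther than $12\rho$ from the other $r$-planes and from all subdivided cubes.

\step1 We count the other punctures. Those on bad edges and on $r$-planes are counted in \eqref{shift}. The chords have $\lesssim n^{3\delta}$ punctures, by \eqref{count}. There are $\lesssim1$ walls within $12\rho$ of a subdivided cube, and by \eqref{wall} the strands have $\lesssim r$ punctures on them. These walls include all those which are not in an $r$-plane. Finally, a puncture on an $r$-plane which is within $12\rho$ of another one lies in a strip of width $24\rho$ about their common line. There are $\lesssim n^{2\delta}$ such strips meeting $\Gamma$, and by (R2) each meets $\lesssim\rho$ edges. Since $\delta\le1/20$, the number of punctures which are not movable is
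\begin{equation}\label{N}
\lesssim n^{1/2-\delta}+n^{\delta-1/2}H.
\end{equation}

\step2 We remove the movable punctures. Fix an $r$-plane $\Pi$, normal to the $e$-th axis. Write points as $(u,z)\in\R^2\times\R$, where $z$ is the $e$-th coordinate measured from $\Pi$. Let $x=(u_x,0)$ be a movable puncture, $a$ the first vertex of its edge, and $t_x\in[n^{1/8},\rho]$ such that its strand misses $a+t_xU_e$. We have $|x-a|_1\le\sqrt3w\le t_x/2$. Hence the surface
\[
\Sigma_x=\{(u,z):\ z\le0,\ |u-u_x|_1+|z|=2t_x\}
\]
lies in $a+t_xU_e$. It misses the other pieces too, since the edge is not bad. So $\Sigma_x\cap\Gamma=\emptyset$. Define
\[
F(u)=\max_x\,(2t_x-|u-u_x|_1)_+,
\]
where $x$ runs over the movable punctures of $\Pi$ (and $F=0$ if there is none). Over the closure of $\{F>0\}$, the graph of $-F$ is contained in $\bigcup_x\Sigma_x$, and thus misses $\Gamma$. For $\lambda\in[0,1]$, set
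\[
h_\lambda(u,z)=\Big(u,\ z+\lambda\big(F(u)-\tfrac12|z+F(u)|\big)_+\Big).
\]
The second coordinate increases in $z$ with slope at least $1/2$. So the $h_\lambda$ form an isotopy by piecewise linear homeomorphisms, and $h_1$ maps the graph of $-F$ onto $\Pi$. Therefore $h_1(\Gamma)$ meets $\Pi$ only at the punctures of $\Gamma$ lying outside the closure of $\{F>0\}$. These are not movable, and $h_1$ is the identity near them.

The isotopy moves points by at most $2\rho$, and is supported within $6\rho$ of the movable punctures of $\Pi$. So its support misses the chords, the subdivided cubes and the other $r$-planes, and the supports attached to distinct planes are disjoint. Let $h$ be the result of performing all these isotopies. Then the number $N$ of punctures of $h(\Gamma)$ satisfies the bound \eqref{N}. Moreover, the supports miss the endpoints of the strands and the boundaries of all walls. Hence, for every strand $A$ and wall $W$,
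\begin{equation}\label{alg}
h(A)\cdot W=A\cdot W.
\end{equation}

\subsection{Proof of Proposition~\ref{prop-dec}}

We apply Lemma~\ref{lem-cut} to $h(\Gamma)$. On each wall of side at least 2, and for each strand, we form as many pairs of opposite punctures as possible. All other punctures are free. By \eqref{count}, \eqref{wall} and \eqref{alg}, $N_0\lesssim n^{3\delta}$. Since $6\delta\le1/2-\delta$, the error in Lemma~\ref{lem-cut}(ii) is bounded as in \eqref{det}.

Call a cell {\it simple} if it has side 1, or if it meets none of the $h(A_i)$. All punctures on its boundary are free. Also, $h$ is the identity on cells of side less than $r$ and on chords, so by (R2) a simple cell meets $h(\Gamma)$ in $\lesssim1$ segments. By Lemma~\ref{lem-cut}(iii) and \eqref{count}, the simple cells contribute $\lesssim n^{3\delta}$ in total.

Let $Q$ be any other cell, and $s$ its side. If the image of a piece under $h$ meets $Q$, the piece meets the $s$-neighborhood of $Q$. Since $Q$ was not subdivided, it meets no chord, and the set $J_Q=\{i:h(A_i)\cap Q\neq\emptyset\}$ has at most two elements. Thus, for $J\subset\{1,\dots,m\}$ and any closure $L_J$ of $\{A_i,\ i\in J\}$, we can write
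\[
\phi_Q(h(L_J))=f_Q(J),
\]
where $f_Q(J)$ depends only on $J\cap J_Q$, and $f_Q(\emptyset)=0$. As $\#J_Q\le2$,
\begin{equation}\label{incl}
f_Q(J)=\sum_{i\in J}f_Q(\{i\})+\sum_{i<j\text{ in }J}\big(f_Q(\{i,j\})-f_Q(\{i\})-f_Q(\{j\})\big).
\end{equation}
We have shown that $[L_J]=[h(L_J)]$ equals the sum of $f_Q(J)$ over the non-simple cells, up to an error bounded as in \eqref{det}. Use this for $L$, for each $\bar A_i$ and for each $\bar A_i\cup\bar A_j$, and sum \eqref{incl} over $Q$. This proves \eqref{det}.

Let $R$ be the bound in \eqref{det} when the family is regular. Otherwise, let $R=Cn^2$, which is a valid bound by Lemma~\ref{lem-links}(d). Regularity and $H$ depend only on the steps. Each condition of regularity involves at most three strands, so the family is regular w.o.p.\ by Lemma~\ref{lem-reg}. By Lemma~\ref{lem-exp},
\[
E[H^2]\le4nE[H]\le Cn^{2-\alpha}\le Cn^{2-4\delta}.
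\]
Hence $E[R^2]\lesssim n^{1-2\delta}$.\qed

\begin{remark}\label{rem-L2}
Suppose that the strands are disjoint parts of $K_n$, or of a walk with at most $3n$ steps, and have at most $n$ vertices each. By \eqref{tail} and \eqref{abs}, the condition on their first vertices holds w.o.p. The left side of \eqref{dec} is always at most $Cn^2$. So its $L^2$-norm is $\lesssim n^{1/2-\delta}$.
\end{remark}

\section{The interaction of two strands}\label{sec-pair}

From now on, $\nu$ is admissible and normalized so that $|\nu|\le g_4$. We set $\epsilon=\delta/3$ and $Y(A)=\nu(\bar A)$. For two strands in general position, and $L=\bar A\cup\bar B$, let
\[
D(A,B)=\tfrac12\,\nu\big([L]-[-L]\big)-Y(A)-Y(B).
\]
By Lemma~\ref{lem-links}(c), $|D(A,B)-\nu(\Delta(A,B))|\le1$. The advantage of $D$ is that it changes sign exactly when $L$ is replaced by $-L$. It vanishes when the convex hulls of $A$ and $B$ are disjoint, since $L$ is then split. Also, $|D(A,B)|\le Cn^2$ for strands with at most $n$ vertices.

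Consider the defect of additivity
\[
\mathcal E(A',A'',B)=D(A'*A'',B)-D(A',B)-D(A'',B).
\]
Apply \eqref{dec} to the closure $\overline{A'*A''}\cup\bar B$ of three strands, and to the closure $\overline{A'*A''}$ of two strands. With $R$ and $R'$ the corresponding bounds, subtraction gives
\begin{equation}\label{biadd}
|\mathcal E(A',A'',B)|\le R+R'+3
\end{equation}
whenever the strands are placed as in Proposition~\ref{prop-dec}.

\subsection{Averaging over the relative position}

Define
\[
I(n)=1+\max\int_{\R^3}E\big[D(A,B+y)^2\big]\,dy,
\]
where $A,B$ are independent walk strands started at 0, and the maximum is over their numbers of vertices, between 3 and $n$. General position holds for $P\otimes dy$-almost every configuration. By the properties of $D$ above, $I(n)\le Cn^{11/2}$.

\begin{lemma}\label{lem-I}
We have $I(n)\le Cn^{5/2-2\epsilon}$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil n^{1-\delta/4}\rceil$ and $M=n/\ell\le n^{\delta/4}$. We prove that
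\begin{equation}\label{rec}
I(n)\lesssim M^2I(2\ell)+n^{5/2-\delta}.
\end{equation}
This suffices. Indeed, $\beta=\limsup\log I(n)/\log n$ is finite, and \eqref{rec} gives
\[
\beta\le\max\big(\delta/2+(1-\delta/4)\beta,\ 5/2-\delta\big).
\]
So $\beta\le\max(2,5/2-\delta)<5/2-2\epsilon$.

\step1 We reduce to short strands. Suppose that $A=A'*A''$. Then $\mathcal E(A',A'',B+y)$ vanishes unless the convex hulls of $A$ and $B+y$ meet, which confines $y$ to a ball of radius $\diam A+\diam B$. If both diameters are at most $w\sqrt n$, then \eqref{biadd} applies for almost all such $y$. Otherwise, we use the bound $Cn^2$ and \eqref{tail}. We obtain
\begin{equation}\label{int-defect}
\int E\big[\mathcal E(A',A'',B+y)^2\big]\,dy\lesssim n^{5/2-2\delta}.
\end{equation}
The same holds when $B$ is split in place of $A$.

Write $A=A_1*A_2*\cdots$, with parts of between $\ell$ and $2\ell$ vertices. If $A$ has fewer than $\ell$ vertices, we keep it as a single part. Do the same for $B$. Each strand has at most $M$ parts. Using \eqref{int-defect} at most $M^2$ times, together with the triangle inequality in $L^2(P\otimes dy)$,
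\begin{equation}\label{to-parts}
\int E\Big[\Big(D(A,B+y)-\sum_{i,j}D(A_i,B_j+y)\Big)^2\Big]dy\lesssim M^4n^{5/2-2\delta}\le n^{5/2-\delta}.
\end{equation}

\step2 We pass to Fourier transforms. Let $a_i,b_j$ be the first vertices of $A_i,B_j$, and
\[
g_{ij}(y)=D(A_i-a_i,\,B_j-b_j+y),\qquad\hat g_{ij}(\xi)=\int e^{\mathrm i\xi\cdot y}g_{ij}(y)\,dy.
\]
These depend only on the steps inside $A_i$ and $B_j$. The transform of $y\mapsto D(A_i,B_j+y)$ is $F_{ij}(\xi)=e^{\mathrm i\xi\cdot(a_i-b_j)}\hat g_{ij}(\xi)$. By \eqref{to-parts} and Plancherel's theorem, \eqref{rec} follows from
\begin{equation}\label{goal}
\int\sum_{i,j,i',j'}\big|E\big[F_{ij}(\xi)\overline{F_{i'j'}(\xi)}\big]\big|\,d\xi\lesssim M^2I(2\ell).
\end{equation}
At least $(|i-i'|-1)_+\,\ell$ steps separate $A_i$ from $A_{i'}$. They enter the expectation only through the phase, and can be integrated out. The same is true for $B$. With $q=|\hat\mu(\xi)|^\ell$, we get
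\begin{equation}\label{cov}
\big|E[F_{ij}\overline{F_{i'j'}}]\big|\le q^{(|i-i'|-1)_++(|j-j'|-1)_+}\,\big|E\big[e^{\mathrm i\xi\cdot Z}\hat g_{ij}\overline{\hat g_{i'j'}}\big]\big|.
\end{equation}
Here $Z$ is a combination, with fixed coefficients in $\{-1,0,1\}$, of the end-to-end vectors of the parts involved. Set $\theta=|\xi|\sqrt\ell$. By \eqref{llt},
\begin{equation}\label{geo}
\sum_{k\in\Z}q^{(|k|-1)_+}\le C\max(1,\theta^{-2}).
\end{equation}
When $\theta\ge1$, we use $2|\hat g_{ij}\hat g_{i'j'}|\le|\hat g_{ij}|^2+|\hat g_{i'j'}|^2$. The integrand in \eqref{goal} is then at most $C\sum_{i,j}E|\hat g_{ij}|^2$. By Plancherel's theorem, this region contributes at most $CM^2I(2\ell)$.

\step3 When $\theta<1$, we use the mirror symmetry. Let $A^0,B^0$ be strands started at 0, with last vertices $a,b$. The reflection $x\mapsto a-x$, together with a reversal of orientations, maps $(A^0,B^0+y)$ to $((A^0)^*,(B^0)^*+a-b-y)$. So flipping both strands changes the sign of $\int D(A^0,B^0+y)\,dy$. Flips preserve $P$, and therefore
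\begin{equation}\label{zero}
E\int g_{ij}(y)\,dy=0.
\end{equation}
The function $g_{ij}$ is supported in $\{|y|\le d_{ij}\}$, where $d_{ij}=\diam A_i+\diam B_j$. Set $G^2=\ell^{3/2}I(2\ell)$. We use the Cauchy--Schwarz inequality on $\{d_{ij}\le w\sqrt\ell\}$, and \eqref{tail} with $|g_{ij}|\le Cn^2$ on the complement. This gives
\begin{equation}\label{L1}
E\Big[\Big(\int|g_{ij}|\Big)^2\Big]\lesssim G^2,\qquad E\Big[d_{ij}\int|g_{ij}|\Big]\lesssim\sqrt\ell\,G.
\end{equation}
By \eqref{cov}, \eqref{geo} and \eqref{L1}, the terms with $i=i'$ or $j=j'$ sum to $\lesssim M^2\theta^{-2}G^2$.

If $i\neq i'$ and $j\neq j'$, the last expectation in \eqref{cov} splits into two factors by independence. Up to conjugation and a change of indices, each has the form $E\int e^{\mathrm i\xi\cdot(y+Z')}g_{ij}(y)\,dy$ with $|Z'|\le d_{ij}$. By \eqref{zero} we may subtract 1 from the exponential. So the modulus of each factor is at most
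\[
2|\xi|\,E\Big[d_{ij}\int|g_{ij}|\Big]\lesssim\theta G,
\]
and these terms sum to $\lesssim M^2\theta^{-4}\theta^2G^2$.

Thus the integrand in \eqref{goal} is $\lesssim M^2\theta^{-2}G^2$ when $\theta<1$. Since $\int_{\theta<1}\theta^{-2}d\xi=4\pi\ell^{-3/2}$, we obtain \eqref{goal}.
\end{proof}

\subsection{Two parts of the same walk}

\begin{lemma}\label{lem-pair}
Let $A,B$ be the strands formed by the vertices $S_k$ over two disjoint intervals of indices, each with between 3 and $n$ elements. Under $P$, we have $\|D(A,B)\|_2\le Cn^{1/2-\epsilon}$.
\end{lemma}

\begin{proof}
Let $d(n)\le Cn^2$ be the supremum of these norms. Take $n$ large, and say that $A$ comes first. Suppose that at least $n/2$ steps separate $A$ from $B$. Given the steps inside $A$ and $B$, their relative position has a density bounded by $Cn^{-3/2}$, by \eqref{llt}. So Lemma~\ref{lem-I} gives
\begin{equation}\label{far}
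E[D(A,B)^2]\le Cn^{-3/2}I(n)\le Cn^{1-2\epsilon}.
\end{equation}
Suppose now that fewer than $n/2$ steps separate them, and let $k=\lceil n/2\rceil$. If $A$ has at least $k+3$ vertices, write $A=A'*A''$, where $A''$ has $k$ vertices. Otherwise set $A''=A$. Likewise, write $B=B''*B'$ where $B''$ has $k$ vertices, or set $B''=B$. By \eqref{biadd} and Remark~\ref{rem-L2}, $D(A,B)$ is the sum of the interactions between the parts of $A$ and those of $B$, up to an error of norm $\lesssim n^{1/2-\delta}$. Every pair except $(A'',B'')$ satisfies \eqref{far}. Hence
\[
d(n)\le d(\lceil n/2\rceil+2)+Cn^{1/2-\epsilon},
\]
and the lemma follows by iteration.
\end{proof}

\section{The central limit theorem}\label{sec-clt}

\subsection{Variance estimates}

We work under $P$, and follow the dyadic scheme of \cite{LG} and \cite[Section 5]{A}. Let $A$ be a walk strand with $k$ vertices, and $V(k)=E[Y(A)^2]$. Flipping $A$ shows that $E[Y(A)]=0$. If $A=A'*A''$, Remark~\ref{rem-L2} and Lemma~\ref{lem-pair} give
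\begin{equation}\label{defect}
\|Y(A)-Y(A')-Y(A'')\|_2\le Ck^{1/2-\epsilon}.
\end{equation}

Halve the set of vertices $l$ times, as evenly as possible, where $k2^{-l}\ge3$. We obtain strands $A^{(1)},\dots,A^{(2^l)}$. The $2^j$ defects created when the strands of generation $j$ are halved depend on disjoint sets of steps. So they are independent and centered, and \eqref{defect} yields
\begin{equation}\label{blocks}
\Big\|Y(A)-\sum_{i=1}^{2^l}Y(A^{(i)})\Big\|_2\le C\sum_{j<l}2^{j/2}(k2^{-j})^{1/2-\epsilon}\le C\sqrt k\,(k2^{-l})^{-\epsilon}.
\end{equation}
Choosing $3\le k2^{-l}<6$, we get $V(k)\le Ck$. Going back to \eqref{defect},
\[
|V(k+k')-V(k)-V(k')|\le C(k+k')^{1-\epsilon}\qquad(k,k'\ge3).
\]
For integers $j,k\ge3$, repeated halving of $j$ now gives
\[
|V(jk)-jV(k)|\le C\sum_{l:\,2^l<j}2^l(jk2^{-l})^{1-\epsilon}\le Cjk^{1-\epsilon}.
\]
Exchanging $j$ and $k$, we find $|V(k)/k-V(j)/j|\le C(k^{-\epsilon}+j^{-\epsilon})$. So $V(k)/k$ has a limit $v=v(\nu)\ge0$, and
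\begin{equation}\label{V}
|V(k)-vk|\le Ck^{1-\epsilon}.
\end{equation}

\subsection{The variance is positive}

We combine the local knots of \cite{DPS,Diao} with a change of signs, of the kind used for the writhe in \cite{JOSTW}.

\begin{lemma}\label{lem-pos}
If $\nu\neq0$, then $v>0$.
\end{lemma}

\begin{proof}
Fix a knot $\kappa$ with $\nu(\kappa)\neq0$. For a polygonal path $\omega$ with distinct endpoints, let $\mathcal B(\omega)$ be the closed ball which has these endpoints as antipodes. We call $\omega$ a {\it pattern} if it is embedded, if it lies in the interior of $\mathcal B(\omega)$ apart from its endpoints, and if closing it by an arc of $\partial\mathcal B(\omega)$ gives a knot $\kappa(\omega)\in\{\kappa,-\kappa\}$. The flip of a pattern is a pattern with the same ball, and $\kappa(\omega^*)=-\kappa(\omega)$.

\step1 Patterns have positive probability. Take a smooth arc of type $\kappa$ properly embedded in a ball, with antipodal endpoints, and radial near them. Starting from one endpoint, inscribe in it an equilateral path with very short edges, and stop within one edge length of the other endpoint. This path is a pattern. We rescale it so that its edges have length $\sqrt3$, and call $k$ their number. Being a pattern is an open condition. So there is $d_0$ such that, with positive probability, $k$ steps of the walk form a pattern whose ball has diameter at most $d_0$.

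\step2 Let $A$ have vertices $S_0,\dots,S_{Mk}$. For $1\le b\le M$, let $\omega_b$ be its sub-path from time $(b-1)k$ to time $bk$. We say that $b$ is {\it isolated} if:
\begin{itemize}
\item $\omega_b$ is a pattern;
\item for each $b'\neq b$, the set $\omega_{b'}\cup\omega_{b'}^*$ meets $\mathcal B(\omega_b)$ at most in the endpoints of $\omega_b$;
\item the chord of $A$ misses $\mathcal B(\omega_b)$.
\end{itemize}
This event is invariant under the flip of any of $\omega_1,\dots,\omega_M$. Set $Z_b=\nu(\kappa(\omega_b))$ if $b$ is isolated, and $Z_b=0$ otherwise. Flipping $\omega_b$ changes the sign of $Z_b$ and preserves the other $Z_{b'}$. So the $Z_b$ are orthogonal.

When $b$ is isolated, $\bar A$ is the connected sum of $\kappa(\omega_b)$ and of a knot which this flip does not affect. Hence the flip changes the sign of $(Y(A)-Z_b)Z_b$, and $E[Y(A)Z_b]=E[Z_b^2]$. By Bessel's inequality,
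\begin{equation}\label{bessel}
V(Mk+1)\ge\sum_bE[Z_b^2]=\nu(\kappa)^2\sum_bP(b\text{ is isolated}).
\end{equation}

\step3 We bound this probability from below for $M/3\le b\le2M/3$ and $M$ large. Condition on $\omega_b$ being a pattern as in Step 1, and let $u$ be the unit vector pointing from its first to its last vertex. Require that $X_j\cdot u\ge1$ for the $Tk$ steps before $\omega_b$ and the $Tk$ steps after it. This has a positive probability, depending only on $T$ and $k$. The corresponding $2T$ sub-paths, and their flips, lie beyond the tangent planes to $\mathcal B(\omega_b)$ at the endpoints of $\omega_b$. So they satisfy the second condition.

A sub-path and its flip stay within their common length of their first vertex. Let $\mathcal L$ be distributed as $|X_1|+\dots+|X_k|$, and independent of $S$. On each side of $\omega_b$, the conditional probability that one of the remaining sub-paths violates the second condition is at most
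\[
\sup_{|x|\ge Tk}\ \sum_{j\ge0}P\big(|x+S_{jk}|\le d_0+\mathcal L\big).
\]
Each term tends to 0 as $|x|\to\infty$, and is at most $C(1+j)^{-3/2}$ by \eqref{llt}. So we can fix $T$ such that this bound is at most $1/4$.

Finally, if the chord meets $\mathcal B(\omega_b)$, the segment joining $-S_{bk}$ to $S_{Mk}-S_{bk}$ passes within $d_0$ of the origin. These two vectors are independent and isotropic. So this event has unconditional probability at most $E[\min(1,Cd_0^2/|S_{bk}|^2)]$, which tends to 0. Thus $P(b\text{ is isolated})\ge c$, and \eqref{bessel} gives $v>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo-main}}

In this section, norms are taken in $L^2(P_n)$. Flipping the whole polygon shows that $E_n[\nu(K_n)]=0$.

\step1 We reduce to short strands. Split $S_0,\dots,S_{n-1}$ as evenly as possible into four consecutive strands $A_1,\dots,A_4$. Then $K_n$ is one of their closures. Any two of them lie on an arc of $K_n$ with at most $4n/5$ steps. So \eqref{abs} and Lemma~\ref{lem-pair} give $\|D(A_i,A_j)\|_2\le Cn^{1/2-\epsilon}$. By Remark~\ref{rem-L2},
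\[
\Big\|\nu(K_n)-\sum_{i=1}^4Y(A_i)\Big\|_2\le Cn^{1/2-\epsilon}.
\]
Halve each $A_i$ a number $l$ of times, where $2^l\le n^{9/10}<2^{l+1}$. Let $Y_1,\dots,Y_{2^{l+2}}$ be the values of $Y$ on the resulting strands, which have of the order of $n^{1/10}$ vertices. By \eqref{blocks} and \eqref{abs}, applied in each $A_i$,
\begin{equation}\label{approx}
\Big\|\nu(K_n)-\sum_jY_j\Big\|_2\le Cn^{1/2-\epsilon/10}.
\end{equation}

\step2 We show that $\mathcal V=\sum_jY_j^2$ is concentrated. By Lemma~\ref{lem-links}(d), $|Y_j|\le Cn^{1/5}$. Let $\mathcal V_i$ be the part of $\mathcal V$ coming from $A_i$. Under $P$, it is a sum of independent terms, with variance at most $Cn^{9/10}n^{4/5}$. By \eqref{V}, its mean under $P$ is $vn/4+O(n^{1-\epsilon/10})$. Using \eqref{abs} for each $i$,
\begin{equation}\label{quad}
\|\mathcal V-vn\|_2\le Cn^{1-\epsilon/10}.
\end{equation}

\step3 Flipping the $j$-th short strand preserves $P_n$, changes the sign of $Y_j$, and preserves the other values. So, given $(|Y_j|)_j$, the $Y_j$ are independent and symmetric. In particular $E_n[(\sum_jY_j)^2]=E_n[\mathcal V]$, and \eqref{main-var} follows from \eqref{approx} and \eqref{quad}.

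Recall that $v>0$ by Lemma~\ref{lem-pos}. On the event $\{|\mathcal V-vn|\le n^{1-\epsilon/20}\}$, the Berry--Esseen theorem gives
\[
\sup_x\Big|P_n\Big(\sum_jY_j\le x\sqrt{vn}\ \Big|\ (|Y_j|)_j\Big)-\Phi(x)\Big|\le C\frac{\max_j|Y_j|}{\sqrt{\mathcal V}}+C\Big|\frac{\mathcal V}{vn}-1\Big|\le Cn^{-\epsilon/20}.
\]
By Chebyshev's inequality, this event fails with probability at most $Cn^{-\epsilon/10}$. The same bound holds for the probability that $|\nu(K_n)-\sum_jY_j|$ exceeds $n^{1/2-\epsilon/20}$. Since $\Phi$ is Lipschitz, \eqref{main-clt} follows with $\gamma=\epsilon/20$.\qed

\section{Appendix}\label{sec-app}

\subsection{Proof of Lemma~\ref{lem-reg}}

Condition (R1) holds w.o.p.\ by \eqref{tail}, and it confines each strand to within $4w\sqrt n$ of its first vertex. Fix the scale $s$. We call a set $F$ {\it $a$-thin} if, uniformly in $x\in\R^3$ and $t\ge1$, the set $F\cap B(x,ts)$ can be covered by $\lesssim t^a$ balls of radius $s$. The whole space is 3-thin, and a line is 1-thin. The $4ws$-neighborhood of an $a$-thin set is $a$-thin.

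\step1 Let $a\in\{1,2,3\}$, and let $F$ be a deterministic $a$-thin set contained in a ball of radius $ts$, with $1\le t\le n^2$. We show that, for any starting point, w.o.p.\ the number of $s$-blocks of a walk strand which meet $F$ is $\lesssim t^{a-1}$.

First, for any $z$,
\begin{equation}\label{green}
\sum_{j=0}^nP\big(|S_{js^2}-z|\le2ws\big)\lesssim\frac1{1+|z|/s}.
\end{equation}
Indeed, the $j$-th term is at most $Cw^3(1+j)^{-3/2}$ by \eqref{llt}. This settles the case $|z|\le4ws$, and in the other case it settles the terms with $j>(|z|/ws)^2$. For smaller $j\ge1$, \eqref{tail} bounds the term by
\[
Ce^{-c|z|^2/(js^2)}\le Ce^{-cw^2/2}\,s\sqrt j/|z|,
\]
and these bounds sum over $j\le n$ to at most $Cs/|z|$.

Let $\mathcal N$ count the $j\le n$ such that the walk is within $ws$ of $F$ at time $js^2$. Let $G$ be the supremum of $E[\mathcal N]$ over the starting point. Cutting $F$ along dyadic shells about this point, we get from \eqref{green}
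\[
G\lesssim\sum_{k\ge0}\min(2^k,t)^a\,2^{-k}\lesssim t^{a-1}.
\]
We now use Khas'minskii's classical argument. With $g=\lceil2G\rceil$, we have $P(\mathcal N>g)\le1/2$ from any starting point. By the strong Markov property, $P(\mathcal N>kg)\le2^{-k}$. Take $k=\lceil w^2\rceil$. Under (R1), a block which meets $F$ starts within $ws$ of $F$, and the claim follows.

\step2 Let $F$ be a deterministic $a$-thin set, with $a\in\{1,2,3\}$, and let $F'$ be its $4ws$-neighborhood. Apply Step 1 to the sets $F'\cap B(x,ts)$, with $x\in\Z^3$ within $n^2$ of the starting point and with integer $t\le n^2$. There are polynomially many of them. Under (R1), each block is covered by $\lesssim1$ balls of radius $s$. We conclude that w.o.p.
\begin{equation}\label{thin}
\begin{array}{c}
\text{the $s$-blocks which come within $4ws$ of $F$ number $\lesssim(\sqrt n/s)^{a-1}$,}\\
\text{and their union is $(a-1)$-thin.}
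\end{array}
\end{equation}

\step3 Let the strands $A_1,A_2,A_3$ start at 0. Apply \eqref{thin} to all lines through two points of $\Z^3\cap B(0,3n)$. Inside $B(0,n)$, any line stays within distance 1 of one of these. This gives (R2).

Next, fix $y,z\in\Z^3\cap B(0,n)$. By \eqref{thin} with $F=\R^3$, the strand $A_1$ is 2-thin. Given $A_1$, apply \eqref{thin} to $F=A_1$ and the strand $A_2+y$. There are $\lesssim\sqrt n/s$ blocks of $A_2+y$ within $4ws$ of $A_1$, and their union $F_2$ is 1-thin. Given $A_1$ and $A_2$, apply \eqref{thin} to $F_2$ and the strand $A_3+z$. There are $\lesssim1$ blocks of $A_3+z$ within $4ws$ of $F_2$. Any point within $2ws$ of the three strands is within $2ws$ of one of these last blocks. So such points are covered by $\lesssim1$ balls of radius $s$.

We take a union bound over $y$, $z$, $s$ and the orderings of the strands. Rounding a translation vector to $\Z^3$ changes distances by at most 1. Under (R1), translations by more than $n/2$ make (R3) and (R4) trivial. So both conditions hold w.o.p.\qed

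\subsection{Proof of Lemma~\ref{lem-exp}}

Fix $e$, and write $U=U_e$. Since $\mu$ is symmetric, a walk strand seen from one of its vertices is contained in the union of two independent infinite walks $S,S'$ started at 0, viewed as polygonal curves. We look for a scale $t\in[n^{1/8},n^{1/4}]$ such that both miss $tU$.

\step1 We study one attempt. Let $t\ge2$, and start the two walks anywhere in $\{|x|_1\le t/2\}$. Let $T$ be the first $k$ such that the $k$-th edge of one of them meets $tU$. Cut time into periods of $\lceil t^2\rceil$ steps, and let $d$ be the diameter of the path over one period. By \eqref{llt}, a walk meets $tU$ during the period following the first $j\ge1$ periods with probability at most $C(jt^2)^{-3/2}E[(3t+d)^3]\le Cj^{-3/2}$. So, for $\lambda\ge1$,
\begin{equation}\label{late}
P(\lambda t^2<T<\infty)\le C\lambda^{-1/2}.
\end{equation}
The set $U$ is compact. It misses $\{|x|_1\le1/2\}$, and also the positive $e$-th half-axis. So a Brownian motion started in $\{|x|_1\le1/2\}$ avoids $U$ forever with a probability bounded below by some $p_0>0$. Set $p=p_0^2/2$. Avoiding $U$ during $[0,\lambda]$ is an open condition on continuous paths. Donsker's theorem, and \eqref{late} with a large fixed $\lambda$, therefore give
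\begin{equation}\label{succ}
P(T=\infty)\ge p
\end{equation}
for all large $t$, uniformly in the starting points.

On $\{T<\infty\}$, set
\[
t'=\max\Big(t,\ 2\max_{k\le T}|S_k|_1,\ 2\max_{k\le T}|S'_k|_1\Big).
\]
By \eqref{tail}, $P(T\le\lambda t^2,\ t'>\lambda t)\le Ce^{-c\lambda}$. With \eqref{late}, this gives $E[(t'/t)^{1/4};\,T<\infty]\le C$. By H\"older's inequality and \eqref{succ}, for $\eta>0$ small enough,
\begin{equation}\label{contract}
E\big[(t'/t)^\eta;\,T<\infty\big]\le C^{4\eta}(1-p)^{1-4\eta}\le1-p/2.
\end{equation}

\step2 Start both walks at 0, with $t_0=n^{1/8}$. If the attempt at scale $t_i$ fails, that is if $T<\infty$, we start a new attempt at that time, with scale $t_{i+1}=t_i'$. The whole past of both walks lies in $\{|x|_1\le t_{i+1}/2\}$, and so misses $t_{i+1}U$. By \eqref{succ}, almost surely some attempt succeeds. Call $t_\infty\ge t_0$ its scale. Then both walks miss $t_\infty U$ at all times. By the strong Markov property and \eqref{contract},
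\[
E\big[(t_\infty/t_0)^\eta\big]\le\sum_{i\ge0}(1-p/2)^i=2/p.
\]
Hence $P(t_\infty>n^{1/4})\le Cn^{-\eta/8}$. A union bound over $e$ gives the lemma, with $\alpha=\eta/8$.\qed

\end{document}
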